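\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Si}{\Sigma}
\newcommand{\pSi}{{\partial\Sigma}}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\vph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathcal E}
\newcommand{\MM}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\dd}{\mathrm d}

\title{\sc Generic finiteness for the Douglas--Plateau problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a generic smooth Jordan curve in $\R^n$, $n\geq 3$, and more generally a generic finite system of such curves, bounds only finitely many orientable minimal surfaces of any given genus. The surfaces may be unstable, branched and self-intersecting. For discs this is a theorem of B\"ohme and Tromba. For other surfaces the obstacle is that the conformal structure can degenerate. Following Rupflin, Struwe and Wright \cite{RSW}, we split the problem into a half-harmonic equation on the boundary and a finite dimensional problem for the domain metric. We show that this system extends real analytically across nodal surfaces once the reciprocal lengths of the necks are treated as independent variables, and we conclude by o-minimality.
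\end{abstract}

\maketitle

\section{Introduction}

\subsection{Minimal surfaces and the half-energy}
Let $C$ be a finite union of circles, let $n\geq3$, and let $\EE$ be the space of smooth embeddings $\ga\colon C\to\R^n$ with the $C^\infty$ topology. We write $\Ga=\ga(C)$. Let $\Si$ be a compact orientable surface, each component of which has non-empty boundary.

For a metric $g$ on $\Si$ and a map $w\colon\pSi\to\R^n$ we denote by $w_g$ the harmonic extension of $w$. The half-energy $E_{1/2}(w,g)$ is the Dirichlet energy of $w_g$. Its variation with respect to the metric is
\begin{equation}\label{eq:var}
\frac{\dd}{\dd s}E_{1/2}(w,g_s)=-\frac12\int_\Si\langle\partial_sg_s,k(w_{g_s},g_s)\rangle\,\dd v_{g_s},
\qquad k(u,g):=u^*g_{\R^n}-\tfrac12|\dd u|_g^2\,g .
\end{equation}

A \emph{minimal surface spanning $\ga$} is a triple $(\Si,g,u)$ such that $u=(\ga\circ\vph)_g$ for a homeomorphism $\vph\colon\pSi\to C$ and such that the stress-energy tensor $k(u,g)$ vanishes. Branch points are allowed, both in the interior and on the boundary. We identify two triples if they differ by a conformal diffeomorphism. We denote by $\MM_h(\ga)$ the set of minimal surfaces spanning $\ga$ whose genus, summed over the components, is at most $h$.

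Each such surface satisfies the half-harmonic map equation
\begin{equation}\label{eq:half}
\ga'(\vph)\cdot\partial_{\nu_g}u=0\quad\text{on }\pSi ,
\end{equation}
where $\nu_g$ is the outward unit normal. Building on \cite{DP} and \cite{RT}, Rupflin, Struwe and Wright \cite{RSW} produce minimal surfaces by treating the boundary map and the metric as separate unknowns. The first is governed by \eqref{eq:half}, which is elliptic whether or not there are branch points. What remains is a finite dimensional problem for the metric, driven by $k(u,g)$. They use this splitting to define a flow, and prove subconvergence when energy does not concentrate and the metric does not degenerate. Here we apply the splitting to degenerating metrics, in order to count solutions.

\subsection{The finiteness problem}
Nitsche conjectured that a reasonably well behaved contour bounds only finitely many solutions of Plateau's problem, see the account in \cite{Ja}. Some assumption is needed, as there are systems of circles in $\R^3$ which bound continua of minimal surfaces \cite{Mo1,GH}.

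The basic positive result is due to B\"ohme and Tromba \cite{BTr}: a generic Jordan curve bounds only finitely many minimal \emph{discs}. The index theorem behind it was extended to higher genus by Tomi and Tromba \cite{TT}, and White \cite{W1} showed that for a generic boundary all immersed solutions are non-degenerate. These two results are local. They do not give finiteness, because the set of solutions of a fixed topological type need not be compact. A sequence of solutions can converge to a surface of lower type while necks pinch or handles collapse. In the existence and Morse theory of the Douglas problem this is prevented by conditions which compare areas of different topological types, see \cite{JS}. Such conditions say nothing about the set of \emph{all} solutions.

Finiteness beyond discs is known in situations where compactness can be proved directly. These include oriented area minimisers in $\R^3$ \cite{HS}, stable embedded surfaces with extremal boundary \cite{Mo2}, and embedded surfaces of fixed genus spanning a generic curve on a convex surface in $\R^3$ \cite{An,W1,W2}. To our knowledge, generic finiteness in higher genus has remained open without such restrictions.

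\subsection{Main results}
Our first theorem settles this question for orientable surfaces, in every codimension.

\begin{thm}\label{thm:1}
There is a residual, and hence dense, set of curves $\ga\in\EE$ for which $\MM_h(\ga)$ is finite for every $h\geq0$. For these curves all minimal surfaces spanning $\ga$ are immersed if $n\geq4$, and have at most simple interior branch points if $n=3$.
\end{thm}

We deduce it from a structure theorem for individual curves. We call $\ga$ \emph{boundary regular} if every minimal surface $(\Si,g,u)$ spanning $\ga$ has the following two properties.
\begin{enumerate}
\item[(B1)] There are no branch points on $\pSi$.
\item[(B2)] If an interior point $p$ is mapped to a point $x\in\Ga$, then $n=3$, the point $p$ is the only interior preimage of $x$, it is not a branch point, and $u$ is transversal to $\Ga$ at $p$.
\end{enumerate}

\begin{thm}\label{thm:2}
Let $\ga\in\EE$ be boundary regular and let $h\geq0$. Then $\MM_h(\ga)$ splits into finitely many classes such that any two surfaces in the same class are joined by a finite chain of smooth families of minimal surfaces spanning $\ga$. In particular, the area takes only finitely many values on $\MM_h(\ga)$, and $\MM_h(\ga)$ is either finite or contains a non-constant smooth one-parameter family.
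\end{thm}

\begin{rmk}
Theorem \ref{thm:2} applies to every $\ga$ whose image lies on the boundary of a strictly convex body in $\R^n$. Indeed, each $x\in\Ga$ is then the only maximum point on $\Ga$ of some linear function, so (B1) and (B2) follow from Hopf's lemma and the strong maximum principle. We do not treat non-orientable surfaces, and we make no claim about the union of the sets $\MM_h(\ga)$ over all $h$.
\end{rmk}

We do not try to classify the ways in which a sequence can degenerate in the interior. A neck $\{zw=t\}$ acts on the rest of the surface only through its Dirichlet-to-Neumann operator, and this operator is real analytic in $t$ and $\lambda=-1/\log|t|$ up to and including $t=\lambda=0$. Together with the ellipticity of \eqref{eq:half}, this shows that the solutions near a nodal limit form a set which is definable in the o-minimal structure $\R_{\mathrm{an,exp}}$. Such a set has finitely many components.

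Several ingredients have classical origins. Analytic sets were first used in Plateau's problem by B\"ohme and Tomi \cite{BTo,To}, for discs. Our use of Jacobi fields with prescribed jets is modelled on White \cite{W4}. To exclude degeneration at the boundary we combine the usual bubbling argument with the extended monotonicity formula of Ekholm, White and Wienholtz \cite{EWW}.

\textbf{Outline of the paper.} In Section \ref{sect:main} we state the key steps and derive both theorems from them. The proofs of these steps follow in Section \ref{sect:generic} for generic curves, in Section \ref{sect:bdry} for the behaviour of sequences near the boundary, in Section \ref{sect:metric} for degenerating metrics, and in Section \ref{sect:fam} for smooth families.

\section{Finiteness of the set of solutions}\label{sect:main}

\subsection{Set-up}\label{subsec:setup}
We use the following classical facts, see \cite[Chapters 2 and 3]{DHT}. A harmonic and weakly conformal map of finite energy, which is continuous up to the boundary and maps it monotonically to $\Ga$, is smooth up to the boundary. Locally, uniform convergence of such maps with bounded energy implies smooth convergence. A minimal surface spanning $\ga$ has finitely many branch points. At each of them $u_z=z^ma(z)$ in a conformal coordinate, with $a$ smooth and $a(0)\neq0$, and on the boundary the order $m$ is even.

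The divergence theorem and the convex hull property give
\begin{equation}\label{eq:iso}
\operatorname{Area}(u|_\Omega)\leq c(\Ga)\operatorname{Length}(u|_{\partial\Omega})
\end{equation}
for every piecewise smooth domain $\Omega\subset\Si$. We define the \emph{curvature measure} of $u$ on $\R^n$ by
\[
\mu=u_*(|K|\,\dd A)+\sum_{p\text{ branch point}}\delta_{u(p)} .
\]
By the Gauss--Bonnet formula its total mass is bounded in terms of $\ga$ and $h$.

The projection $\Pi$ onto the tangent plane extends smoothly across the branch points. Hence so does the normal bundle, and for $n=3$ the Gauss map $N$. We write $v^\perp=v-\Pi v$. On normal fields we consider the Jacobi operator
\[
Jf=\Delta_g^\perp f+Bf,\qquad \langle Bf,f\rangle=|(\dd\Pi)f|^2_g,\quad B\text{ symmetric}.
\]
Away from the branch points this is the usual Jacobi operator multiplied by the conformal factor. It has smooth coefficients on all of $\Si$, it is formally self-adjoint, and it has the unique continuation property. If $u_s$ is $g_s$-harmonic, and $k(u_s,g_s)$ vanishes at $s=0$ together with its $s$-derivative, then the mean curvature also vanishes to first order at $s=0$. Thus
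\begin{equation}\label{eq:jacobi}
J(\partial_su_s)^\perp=0\quad\text{at }s=0 .
\end{equation}

We call $\ga$ \emph{bumpy} if it is boundary regular and every minimal surface spanning $\ga$ has the following two properties.
\begin{enumerate}
\item[(N1)] The only solution of $Jf=0$ with $f|_\pSi=0$ is $f=0$.
\item[(N2)] If $p$ is an interior branch point, then $n=3$, the order of $p$ is one, and $\dd N(p)\neq0$.
\end{enumerate}

\begin{prop}\label{prop:generic}
The bumpy curves form a residual subset of $\EE$.
\end{prop}

\subsection{Sequences of minimal surfaces}
We describe degenerating conformal structures by plumbing. Let $\Si^*$ be a compact Riemann surface with boundary, which may be disconnected and may have closed components. Let $Z$ be a finite set of interior points, divided into $\ell\geq0$ pairs. Choose conformal coordinates $z_i,w_i$, centred at the two points of the $i$-th pair and defined on disjoint discs of radius $2$. Let $g_\tau$, for $\tau$ near $0\in\R^d$, be a real analytic family of smooth metrics on $\Si^*$, with $g_0$ in the given conformal class, which is independent of $\tau$ on these discs and near $\pSi^*$.

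We denote by $S$ the complement in $\Si^*$ of the open unit discs. For $t\in\mathbb C^\ell$ with $0<|t_i|<1$ we let $\Si(\tau,t)$ be the Riemann surface obtained from $(S,g_\tau)$ by attaching the necks
\[
\{z_iw_i=t_i,\ |z_i|\leq1,\ |w_i|\leq1\},\qquad i=1,\dots,\ell .
\]

\begin{prop}\label{prop:compact}
Let $\ga$ be boundary regular and let $(\Si_k,g_k,u_k)$ be a sequence in $\MM_h(\ga)$. After passing to a subsequence there are data $\Si^*,Z,g_\tau$ as above such that $(\Si_k,g_k)$ is conformally equivalent to $\Si(\tau_k,t_k)$, where $(\tau_k,t_k)\to0$, and such that $u_k|_S$ converges smoothly to a map $u$. Moreover, $u|_{\pSi^*}=\ga\circ\vph$ for a diffeomorphism $\vph\colon\pSi^*\to C$.
\end{prop}

Fix $\alpha\in(0,1)$. A \emph{smooth family} is a family of minimal surfaces spanning $\ga$, parametrised by a connected finite dimensional manifold, which locally has the form $(\Si,g_s,\ga_{g_s})$. Here $\Si$ is fixed, $\pSi=C$, each $g_s$ is smooth, and $s\mapsto g_s$ is smooth as a map into $C^{3,\alpha}$.

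\begin{prop}\label{prop:tame}
For a subsequence as in Proposition \ref{prop:compact}, there are finitely many smooth families which together contain $(\Si_k,g_k,u_k)$ for all large $k$.
\end{prop}

\begin{lemma}\label{lemma:family}
The area is constant on every smooth family. If $\ga$ is bumpy, then all members of a smooth family are the same minimal surface.
\end{lemma}

\begin{proof}[Proof of Theorems \ref{thm:1} and \ref{thm:2}]
Let $\ga$ be boundary regular. Call two elements of $\MM_h(\ga)$ equivalent if they are joined by a finite chain of smooth families. By Propositions \ref{prop:compact} and \ref{prop:tame}, every sequence in $\MM_h(\ga)$ has two equivalent terms. So there are only finitely many classes, and by Lemma \ref{lemma:family} the area is constant on each of them. This proves Theorem \ref{thm:2}. If $\ga$ is bumpy, then each class is a single point by Lemma \ref{lemma:family}. Theorem \ref{thm:1} now follows from Proposition \ref{prop:generic}, together with (B1) and (N2).
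\end{proof}

\section{Analysis of generic boundary curves}\label{sect:generic}

We first show that, for generic $\ga$, any branching or incidence which occurs at all persists to first order under every variation of $\ga$. We then check that a failure of (B1), (B2), (N1) or (N2) cannot persist in this way.

\subsection{Lifting variations of the curve}

\begin{lemma}\label{lemma:sard}
Let $O\subset\EE\times\R^d$ be open and let $F_i\colon O\to\R$ be countably many functions. Suppose that for each $r$ they are of class $C^r$ with respect to some $C^m$-norm on $\EE$. Then the following holds for all $\ga$ outside a meagre set. If $(\ga,x)$ is a common zero of the $F_i$, then for each $\eta\in C^\infty(C,\R^n)$ there is $y\in\R^d$ with $\dd F_i(\ga,x)(\eta,y)=0$ for all $i$.
\end{lemma}

\begin{proof}
Let $F\colon O\to\R^j$ consist of finitely many of the $F_i$. Let $X_F$ be the set of zeros of $F$ at which $\dd F$ is onto but $\partial_xF$ is not.

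Given a point of $X_F$, choose a finite dimensional space $Y\subset C^\infty(C,\R^n)$ such that $\dd F|_{Y\times\R^d}$ is onto near this point. Within that region choose a closed product neighbourhood whose second factor is compact. The part of $X_F$ in this neighbourhood has closed projection to $\EE$. By Sard's theorem the projection meets each affine space $\ga+Y$ in a null set, so it is nowhere dense. As $O$ is second countable, the projection of $X_F$ is meagre.

Now let $\ga$ lie outside the projections of the countably many sets $X_F$, and let $(\ga,x)$ be a common zero. From any finite set of the $F_i$ we can select an $F$ whose differentials at $(\ga,x)$ are independent and span the others. Then $\partial_xF$ is onto. So any finitely many of the equations $\dd F_i(\eta,y)=0$ have a common solution $y$. Their solution sets are affine subspaces of $\R^d$, and hence all the equations have a common solution.
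\end{proof}

We consider surfaces with marked points, and one of the following conditions on $u$. Here $p_1,p_2$ are distinct interior points and $q\in\pSi$.
\begin{enumerate}
\item[(a)] No condition.
\item[(b$_j$)] The derivatives of $u$ of orders $1,\dots,j$ vanish at a marked point, where $j\in\{1,2\}$.
\item[(c$_l$)] $u(p_i)=u(q)$ for $i=1,\dots,l$, where $l\in\{1,2\}$.
\item[(d)] $u(p_1)=u(q)$ and $\dd u(p_1)=0$.
\end{enumerate}
Each of them is a finite system $\LL u=0$ of linear equations.

\begin{lemma}\label{lemma:lift}
The following holds for all $\ga$ in a residual subset of $\EE$. Let $(\Si,g,u)$ be a minimal surface spanning $\ga$ which satisfies one of the conditions $\LL u=0$. Then for each $\eta\in C^\infty(C,\R^n)$ there are $v\in C^3(\Si,\R^n)$ and $\xi\colon\pSi\to\R$ with
\begin{equation}\label{eq:lift}
Jv^\perp=0,\qquad v|_\pSi=\eta\circ\vph+\xi\,\ga'(\vph),\qquad \LL v=0 .
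\end{equation}
\end{lemma}

\begin{proof}
Fix $\Si$, the marked points and $\LL$. Up to diffeomorphism there are countably many choices. By Teichm\"uller theory there are countably many smooth finite dimensional families of metrics $g_\tau$ which represent all conformal structures on the marked surface. Fix one such family.

For $\vph\in H^6(\pSi,C)$ put $u=(\ga\circ\vph)_{g_\tau}\in C^5(\Si)$ and
\[
G(\vph,\tau,\ga)=\ga'(\vph)\cdot\partial_{\nu_{g_\tau}}u\in H^5(\pSi).
\]
This map is of class $C^r$ for $\ga\in C^{r+8}$. With $\Lambda$ the Dirichlet-to-Neumann operator of $g_\tau$ we have
\[
\partial_\vph G\,\xi=\ga'(\vph)\cdot\Lambda\big(\xi\ga'(\vph)\big)+\xi\,\ga''(\vph)\cdot\partial_\nu u .
\]
This is an elliptic operator of order one, and so it is Fredholm.

By the Lyapunov--Schmidt reduction, all zeros of $G$ near a given one have the form $\vph=\vph(\kappa,\tau,\ga)$, where $\kappa$ lies in a finite dimensional space. The function $\vph(\kappa,\tau,\ga)$ is defined on a $C^9$-neighbourhood of the given curve, and there it is of class $C^r$ for $\ga\in C^{r+8}$. By \eqref{eq:half}, countably many such charts cover all minimal surfaces.

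In each chart we apply Lemma \ref{lemma:sard} with $x=(\kappa,\tau)$. As functions $F_i$ we take the components of $\LL u$ and the components of $k(u,g_\tau)$ at a countable dense set of points. Let $v$ be the derivative of $u$ in the direction $(\eta,y)$ given by that lemma. The last two identities in \eqref{eq:lift} are then clear, and the first is \eqref{eq:jacobi}.
\end{proof}

\subsection{Jacobi fields with prescribed jets}
We denote by $\nabla$ the normal connection and by $\nabla^2_\circ f$ the trace-free symmetric part of $\nabla^2f$. Along $\pSi$ we write $\nabla_\theta$ for the tangential derivative.

\begin{lemma}\label{lemma:jets}
Let $(\Si,g,u)$ satisfy \textup{(N1)}. Let $p_i$ be finitely many distinct interior points, let $q\in\pSi$, and let $I\subset\pSi\setminus\{q\}$ be open and dense in $\pSi$. Let $f$ range over the solutions of $Jf=0$ whose boundary values are smooth and compactly supported in $I$. Then
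\[
f(p_i),\quad\nabla f(p_i),\quad\nabla_\circ^2f(p_i),\quad\nabla_\nu f(q),\quad\nabla_\theta\nabla_\nu f(q)
\]
take all values, independently of each other.
\end{lemma}

\begin{proof}
Suppose that a linear combination of these quantities vanishes for all such $f$. Write it as $\langle T,f\rangle+\langle T',\nabla_\nu f\rangle$, where $T$ is a distribution on $\Si$ supported at the $p_i$, and $T'$ is a distribution on $\pSi$ supported at $q$.

By (N1) there is a distribution $\zeta$ with $J\zeta=T$ and boundary values $T'$. It is smooth up to the boundary away from the $p_i$ and $q$. Green's formula gives
\[
0=\langle T,f\rangle+\langle T',\nabla_\nu f\rangle=\int_\pSi\nabla_\nu\zeta\cdot f .
\]
So $\zeta$ has vanishing Cauchy data on $I$. By unique continuation it vanishes away from the $p_i$ and $q$.

It follows that $T'=0$, and that $\zeta$ is a finite sum of derivatives of Dirac masses at the $p_i$. If $\zeta\neq0$, then at some $p_i$ the symbol of the highest order part of $T=J\zeta$ is non-zero and divisible by the symbol of the Laplacian. This is impossible, since $T$ has order at most two and its second order part is trace-free. Hence $T=0$.
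\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:generic}]
Let $\ga$ be as in Lemma \ref{lemma:lift} and let $(\Si,g,u)$ span $\ga$. The vector $\ga'(\vph)$ is tangent to the surface, so $f=v^\perp$ has boundary values $(\eta\circ\vph)^\perp$. Every smooth normal field along $\pSi$ which is supported away from the branch points has this form.

If $J\zeta=0$ and $\zeta|_\pSi=0$, then (a) and Green's formula give $\int_\pSi\nabla_\nu\zeta\cdot(\eta\circ\vph)=0$ for all $\eta$. Hence $\nabla_\nu\zeta=0$, and so $\zeta=0$. This proves (N1).

Thus $f$ is determined by $\eta$. We can prescribe its jets as in Lemma \ref{lemma:jets}, using only variations $\eta$ which vanish near $\vph(q)$. For these we have
\begin{equation}\label{eq:line}
v(q)\in\R e,\qquad e:=\ga'(\vph(q)).
\end{equation}

Suppose that $q$ is a branch point. Its order is at least two, so (b$_2$) holds at $q$ and $v=v(q)+O(|z|^3)$. The $2$-jet of $f$ at $q$ is then that of the normal part of the constant vector $v(q)$. By \eqref{eq:line} it lies in a fixed line. But by Lemma \ref{lemma:jets} these jets fill at least $2(n-2)\geq2$ dimensions. This contradiction proves (B1).

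Let $p$ be an interior branch point. By (b$_1$), the $1$-jet of $f$ at $p$ is that of the normal part of the constant vector $v(p)\in\R^n$. As this jet is arbitrary, $3(n-2)\leq n$, and so $n=3$. Moreover the map $c\mapsto(c\cdot N(p),c\cdot\dd N(p))$ is onto, so $\dd N(p)\neq0$. If the order of $p$ were at least two, then by (b$_2$) the $2$-jet of $f$ would also be determined by $v(p)\in\R^3$, while these jets fill five dimensions. This proves (N2).

Finally, suppose that (c$_l$) holds. Then $v(p_i)=v(q)$, so by \eqref{eq:line} the tuple $(f(p_i))_{i\leq l}$ is a multiple of $(e^\perp(p_i))_{i\leq l}$. As it is arbitrary, we get $l=1$, $n=3$ and $e^\perp(p_1)\neq0$. If $p_1$ were a branch point, then by (d) the whole $1$-jet of $f$ at $p_1$ would lie in a fixed line, which is impossible. This proves (B2).
\end{proof}

\section{Analysis of sequences near the boundary}\label{sect:bdry}

In $\R^3$, transversal intersections of a minimal surface with its own boundary cannot be removed by perturbing $\ga$. We therefore have to show that no topology is lost at such points.

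\subsection{Transversal crossings}
We use Allard's interior and boundary regularity theorems \cite{Al1,Al2} in the following form. Suppose that stationary integral varifolds, with smoothly converging or empty boundaries, converge to a smooth embedded surface with multiplicity one. Then the convergence is locally smooth. Also, a non-trivial stationary integral cone with boundary a line and density at most $\frac12$ is a half-plane.

We also use the standard curvature estimate for surfaces of small total curvature, see \cite{An,W2,W3}. For each $\delta>0$ there is $\eps(\delta)\in(0,1)$ with the following property. Let $u$ be a branched minimal surface which is proper in $B_r(x)$. Suppose that its boundary in $B_r(x)$ is empty or is an embedded arc which, after scaling by $1/r$, is $C^3$-close to a line. Then
\begin{equation}\label{eq:epsreg}
\mu(B_r(x))\leq\eps(\delta)\quad\Longrightarrow\quad |A|\leq\delta/r\ \text{ on }u^{-1}(B_{r/2}(x)),
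\end{equation}
where $A$ is the second fundamental form. There are no branch points in this ball, as $\eps(\delta)<1$. Consequently, along a sequence with bounded area, every atom of a weak limit of the curvature measures has mass at least $\eps_0:=\eps(1)$, and away from the atoms the sheets subconverge smoothly.

A \emph{crossing} in a ball $B\subset\R^3$ is the sum of two smooth properly embedded surfaces $M_1,M_2$ which meet transversally. We require that $M_1$ has no boundary in $B$, and that the boundary $\partial M_2$ in $B$ is empty or is an arc transversal to $M_1$.

\begin{lemma}\label{lemma:cross}
Let $u_k$ be branched minimal surfaces which are proper in $B$ and converge as varifolds to a crossing. Suppose that their boundaries in $B$ are empty if $\partial M_2$ is empty, and otherwise parametrise arcs $\Ga_k$ homeomorphically, where $\Ga_k\to\partial M_2$ smoothly. If the curvature measures $\mu_k$ converge weakly to a Radon measure $\mu$, then $\mu$ has no atoms.
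\end{lemma}

\begin{proof}
By Allard's theorems all atoms lie on $M_1\cap M_2$. We call an atom a \emph{boundary atom} if it lies on $\partial M_2$, and an \emph{interior atom} otherwise. Its \emph{angle} is the angle which $M_1$ makes there with $\partial M_2$ in the first case, and with $M_2$ in the second. We exclude first interior atoms and then boundary atoms, for all sequences as in the lemma, by the same argument.

Fix one of the two types and fix $\beta>0$. Suppose that atoms of this type with angle at least $\beta$ exist, and let $m\geq\eps_0$ be the infimum of their masses. Choose constants $\delta\ll\sigma\ll\beta$ and put $\eps=\min(\eps(\delta),\eps_0)$. Consider a sequence which has such an atom at $0$, of mass $m'<m+\eps/2$.

We take $T_0M_1$ to be horizontal and write $x=(x',x_3)$. Choose $R$ so small that $\mu(\bar B_{4R}\setminus\{0\})<\eps/4$, that $M_1$ and $M_2$ are $\delta$-close in $C^1$ to their tangent planes in $B_{4R}$, and that $\partial M_2$ is almost straight there.

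Among the closed balls with centre in $\bar B_R$ and $\mu_k$-measure at least $m'-\eps/2$, choose a ball $\bar B_{\rho_k}(y_k)$ of least radius $\rho_k\geq0$. In the boundary case we admit only centres on $\Ga_k$. Then $\rho_k\to0$ and $y_k\to0$, and $\mu_k(B_{3R}\setminus\bar B_{\rho_k}(y_k))\leq\eps$ for large $k$. So \eqref{eq:epsreg} gives
\begin{equation}\label{eq:neck}
|A|\leq\frac{c\,\delta}{|x-y_k|}\qquad\text{for }2\rho_k\leq|x-y_k|\leq2R,\quad x\neq y_k,
\end{equation}
with a universal constant $c$.

\emph{Step 1: the sheet near $M_1$ does not tilt.} The gradient of a minimal graph is an open or a constant map, because the Gauss map is conformal. Hence we have:
\begin{enumerate}
\item[($*$)] If the gradient of a minimal graph over an annulus has oscillation at most $b$ on each of the two boundary circles, then its oscillation on the annulus is at most $4b$.
\end{enumerate}
Indeed, the image is compact and connected, and its boundary lies in two discs of radius $b$. So the image lies in the union of these discs, and the discs meet.

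Near $|x'-y_k'|=R$ the sheet of $u_k$ which converges to $M_1$ is a graph with slope $O(\delta)$. We continue it inwards as a graph over $\{s<|x'-y_k'|\leq R\}$ with slope less than $\sigma$, for as long as it stays outside $\bar B_{2\rho_k}(y_k)$. By \eqref{eq:neck} its gradient has oscillation $O(\delta)$ on each circle about $y_k'$. By ($*$) its slope therefore stays below $\sigma/2$. It cannot reach the boundary of the surface, where the tangent plane contains the tangent of $\Ga_k$. So the continuation ends only when $s=0$ or when the graph reaches $\bar B_{2\rho_k}(y_k)$.

Suppose that it reaches $s=0$ for infinitely many $k$, as it must if $\rho_k=0$. Then this sheet closes up to a graph over the whole disc. The rest of the surface converges to $M_2$ with multiplicity one. By Allard's theorems both parts converge smoothly, and there is no atom. So for large $k$ we have $\rho_k>0$, and the graph reaches $\bar B_{2\rho_k}(y_k)$ at some $s\leq2\rho_k$. In the interior case the same holds for the sheet near $M_2$.

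\emph{Step 2: the blow-up is flat.} We translate by $-y_k$ and scale by $1/\rho_k$. A subsequence converges to an integral varifold $V$. In the interior case $V$ is stationary and, by monotonicity, has density at most $2$ at infinity. In the boundary case it has density at most $\frac32$ at infinity. Its first variation is then $\omega\,\dd\mathcal H^1$ on the line $L=T_0\partial M_2$, where $|\omega|\leq1$ and $\omega\perp L$. By Step 1, $V$ contains a minimal graph $E_1$ over $\{|x'|>2\}$ with slope at most $\sigma$.

In the interior case $V$ also contains such a graph $E_2$ over an exterior domain in $T_0M_2$. The two graphs meet at some point $x$, where $V$ has density at least $2$. By monotonicity $V$ is a cone with vertex $x$. A smooth conical minimal surface is flat, so each $E_i$ lies in a plane $P_i$ through $x$. Comparing densities, we get $V=P_1+P_2$.

In the boundary case, a tangent cone of $V$ at infinity contains a plane coming from $E_1$. The remainder has density at most $\frac12$. Its support contains $L$, since the surfaces have density at least $\frac12$ along their boundaries. So it is a half-plane bounded by $L$. By Allard's theorem, $V-E_1$ is smoothly close to this half-plane on large annuli, and hence it crosses $E_1$. We obtain a point $x\notin L$ at which $V$ has density at least $2$.

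We now argue as in \cite{EWW}. In the plane spanned by $x$ and $L$, let $H$ be the half-plane bounded by $L$ which does not contain $x$, and let $\omega_H$ be its outward conormal. For $p\in L$ we have
\[
\omega\cdot(p-x)\leq\operatorname{dist}(x,L)=-\omega_H\cdot(p-x).
\]
So the boundary term in the monotonicity formula for $V+H$ at $x$ has the favourable sign, and the area ratio is non-decreasing. It is at least $2$ for small radii and at most $\frac32+\frac12$ at infinity, so it is constant. Therefore $\omega=-\omega_H$, and $V+H$ is a stationary cone with vertex $x$ and density $2$. As before it contains a plane $P_1\supset E_1$. The remainder has density one, so it is the plane containing $H$. Thus $V$ is the sum of $P_1$ and a half-plane bounded by $L$.

\emph{Step 3: conclusion.} We apply ($*$) to the circles of radii $3\rho_k$ and $r$, where $r$ is small and fixed. On the inner circle the oscillation of the gradient tends to zero, by Step 2. On the outer circle the gradient is $O(r)$ in the limit. So $P_1$ has slope $O(r)$ for every $r$, and it is parallel to $T_0M_1$. In the interior case $P_2$ is likewise parallel to $T_0M_2$.

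Hence on every ball the rescaled surfaces converge to a crossing whose angle is again at least $\beta$. By the minimality of $\rho_k$, any atom of the given type for the rescaled sequence has mass at most $m'-\eps/2<m$. So there is no such atom. In the boundary case interior atoms have already been excluded. Thus the rescaled surfaces converge smoothly to a flat limit, and $\mu_k(\bar B_{\rho_k}(y_k))\to0$. This contradicts $m'-\eps/2>0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:compact}}
We may assume that the $\Si_k$ are diffeomorphic and induce the same orientation on $\Ga$. We fix three points on each component of $\Ga$ and mark their preimages in $\pSi_k$.

We use the Deligne--Mumford compactness theorem for bordered surfaces \cite{Liu}, and plumbing coordinates \cite{HK} for the Schottky doubles. They give a subsequence with $\Si_k=\Si(\tau_k,t_k)$ and $(\tau_k,t_k)\to0$, provided that for the moment we also allow $Z$ to contain pairs of boundary points. For such a pair the discs are replaced by half-discs, and the neck is a strip with two sides on $\pSi_k$. The marked points are fixed, distinct points of $\pSi^*\setminus Z$. No boundary circle shrinks to a point, since each carries marked points. By stability, an arc which crosses a strip from one side to the other never cuts off a disc with fewer than two marked points. Our main task is to show that there are no strips.

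\emph{Step 1: the limit map.} The $u_k$ are bounded, and by \eqref{eq:iso} they have bounded energy. A small half-disc in $\Si^*\setminus Z$ contains at most one marked point. So by the Courant--Lebesgue lemma the boundary values are equicontinuous on compact subsets of $\pSi^*\setminus Z$. A subsequence therefore converges smoothly on compact subsets of $\Si^*\setminus Z$ to a harmonic, weakly conformal map $u$ of finite energy.

Let $\eps>0$. By the Courant--Lebesgue lemma there are arbitrarily small circles or half-circles about the points of $Z$ whose images under $u$ have length less than $\eps$. The same then holds for $u_k$ if $k$ is large. The interior points of $Z$ are removable singularities of $u$. At a boundary point of $Z$ the monotone map $u|_{\pSi^*}$ has one-sided limits, and they agree because of the short half-circles. So $u$ is continuous on $\Si^*$, and hence smooth.

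\emph{Step 2: the limit spans $\ga$.} Consider the part of a strip between its two short half-circles. For small $\eps$ its two sides are mapped to the same component of $\Ga$. Their images are positively oriented arcs $[a,b]$ and $[b',a']$, where $|a-a'|<\eps$ and $|b-b'|<\eps$. The three marked points lie in the complementary arcs $[b,b']$ and $[a',a]$, so these cannot both be short. Hence one of them covers all but $O(\eps)$ of the component. So the images of both sides have length $O(\eps)$.

It follows that no boundary length is lost in the limit. Each circle of $\pSi^*$ is mapped monotonically, with non-negative degree, to a component of $\Ga$. So each component of $\Ga$ is covered exactly once by exactly one circle, and $u$ is constant on the other circles. If $u$ is constant on a boundary arc, then by conformality its gradient vanishes there, and $u$ is constant on that component of $\Si^*$. It is also constant on the closed components. Thus the union $\Si'$ of the components on which $u$ is non-constant is a minimal surface spanning $\ga$.

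Remove from $\Si_k$ the part of $\Si'$ outside the small circles and half-circles. For large $k$, the boundary of what remains has image of length $O(\eps)$. By \eqref{eq:iso} its area is $O(\eps)$. Hence $u_k$ converges to $u|_{\Si'}$ in the sense of varifolds.

\emph{Step 3: there are no strips.} We may assume that the curvature measures converge weakly. By (B1) and (B2), near each point of $\Ga$ the limit varifold is either an embedded half-disc with multiplicity one or a crossing. By Allard's boundary theorem and Lemma \ref{lemma:cross}, the limit measure has no atoms on $\Ga$. So by \eqref{eq:epsreg}, in a fixed neighbourhood of $\Ga$ the $u_k$ are immersions with uniformly bounded second fundamental form.

Consequently, an arc with endpoints on $\pSi_k$ and with sufficiently short image lies in a graphical half-disc. It therefore cuts off a disc with at most one marked point. Applied to the short half-circles from Step 1, this contradicts stability. So there are no strips, and $Z$ lies in the interior. Then $\pSi^*=\pSi'$, and $\vph$ is a diffeomorphism by (B1). \qed

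\section{Analysis of degenerating metrics}\label{sect:metric}

In this section we prove Proposition \ref{prop:tame}. We identify $\pSi^*$ with $C$ by means of $\vph$, so that $u=\ga$ on $C$. We write $\partial S=C\cup C'$, where $C'$ consists of the circles $|z_i|=1$ and $|w_i|=1$. After a conformal change, $g_\tau$ is a standard flat cylinder near each circle of $\partial S$.

\subsection{The Dirichlet-to-Neumann operator of a neck}
Consider one neck $\{zw=t\}$ with its cylindrical metric. For $m\geq1$, the harmonic function $az^m+b\bar w^m$ has boundary values $xz^m$ on $|z|=1$ and $y\bar w^m$ on $|w|=1$, where
\[
x=a+b\bar t^m,\qquad y=at^m+b .
\]
Its outward normal derivatives have the coefficients $m(a-b\bar t^m)$ and $m(b-at^m)$. So the Dirichlet-to-Neumann operator of the neck acts on the coefficients $(x,y)$ by the matrix
\begin{equation}\label{eq:dtn}
\frac{m}{1-|t|^{2m}}\begin{pmatrix}1+|t|^{2m}&-2\bar t^m\\-2t^m&1+|t|^{2m}\end{pmatrix},
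\end{equation}
and on the conjugate modes by the conjugate matrix. On constant boundary values it acts by
\begin{equation}\label{eq:dtn0}
\lambda\begin{pmatrix}1&-1\\-1&1\end{pmatrix},\qquad\text{where }\lambda=-\frac1{\log|t|}.
\end{equation}

We now treat $t\in\mathbb C^\ell$ and $\lambda\in\R^\ell$ as \emph{independent} variables, and use the matrices \eqref{eq:dtn} and \eqref{eq:dtn0} to define
\[
\Lambda_{t,\lambda}\colon C^{4,\alpha}(C')\to C^{3,\alpha}(C').
\]
The matrix \eqref{eq:dtn} is holomorphic in $t$ and $\bar t$, regarded as separate variables of modulus less than $\frac12$, and it differs from $m\,\mathrm{Id}$ by $O(m2^{-m})$. Hence $\Lambda_{t,\lambda}$ is real analytic near $(t,\lambda)=(0,0)$. The operator $\Lambda_{0,0}$ is the Dirichlet-to-Neumann operator of the discs removed from $\Si^*$.

If $t_i\neq0$ and $\lambda_i=-1/\log|t_i|$ for all $i$, then a harmonic function $U$ on $S$ extends harmonically across the necks if and only if $\partial_\nu U+\Lambda_{t,\lambda}U=0$ on $C'$.

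\subsection{An analytic system}
As $\ga$ is only smooth, the map $\vph\mapsto\ga\circ\vph$ is not analytic. We avoid this map by moving the boundary parametrisation into the metric.

Let $(\theta,r)$ be flat coordinates near $C=\{r=0\}$. Let $\chi(r)$ be a cut-off function which is supported in this collar and equals $1$ near $r=0$. For small $\xi\in C^{4,\alpha}(C)$ define a diffeomorphism of $S$ and a metric by
\[
\Phi_\xi(\theta,r)=(\theta+\chi(r)\xi(\theta),r),\qquad g_{\tau,\xi}=\Phi_\xi^*g_\tau .
\]
In the collar, $g_{\tau,\xi}$ is a polynomial in $\xi$ and $\xi'$. Thus $g_{\tau,\xi}\in C^{3,\alpha}$ is real analytic in $(\tau,\xi)$. For $U\in C^{4,\alpha}(S,\R^n)$ we consider the system
\begin{equation}\label{eq:system}
\begin{aligned}
\Delta_{g_{\tau,\xi}}U&=0&&\text{in }S,\qquad& U-\ga&=0&&\text{on }C,\\
\partial_\nu U+\Lambda_{t,\lambda}U&=0&&\text{on }C',\qquad&\ga'\cdot\partial_{\nu_{g_{\tau,\xi}}}U&=0&&\text{on }C .
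\end{aligned}
\end{equation}
The last equation is \eqref{eq:half}. The left hand sides define a real analytic map of $(U,\xi,\tau,t,\lambda)$ into
\[
C^{2,\alpha}(S,\R^n)\times C^{4,\alpha}(C,\R^n)\times C^{3,\alpha}(C',\R^n)\times C^{3,\alpha}(C).
\]

Write $u_k|_C=\ga\circ\vph_k$. Then $\vph_k\to\mathrm{id}$ smoothly, and we define
\[
\xi_k=\vph_k^{-1}-\mathrm{id},\qquad U_k=u_k\circ\Phi_{\xi_k},\qquad\lambda_{k,i}=-1/\log|t_{k,i}| .
\]
The tuples $(U_k,\xi_k,\tau_k,t_k,\lambda_k)$ solve \eqref{eq:system} and converge to $(u,0,0,0,0)$, which is therefore also a solution.

\begin{lemma}\label{lemma:fredholm}
The linearisation of \eqref{eq:system} with respect to $(U,\xi)$ at $(u,0,0,0,0)$ is a Fredholm operator.
\end{lemma}

\begin{proof}
As $u$ is smooth, we can replace the variation $\dot U$ of $U$ by the new unknown $W=\dot U-\chi\,\xi\,\partial_\theta u$. Since the Laplacian and the normal derivative commute with pull-back by $\Phi_\xi$, the linearisation becomes
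\[
(W,\xi)\mapsto\Big(\Delta_{g_0}W,\ \ W|_C+\xi\ga',\ \ (\partial_\nu+\Lambda_{0,0})W|_{C'},\ \ \ga'\cdot\partial_\nu W+\xi\,\ga'\cdot\partial_\theta\partial_\nu u\Big).
\]
Extend $W$ harmonically to the removed discs. For fixed $\xi$ the first three components are then the Dirichlet problem for the Laplacian on $\Si^*$, with a prescribed jump of the normal derivative along $C'$. This problem is Fredholm, its kernel and cokernel being the constants on the closed components of $\Si^*$.

We eliminate $W$. Up to an operator of finite rank, we are left with
\[
\xi\mapsto-\ga'\cdot\Lambda(\xi\ga')+\xi\,\ga'\cdot\partial_\theta\partial_\nu u ,
\]
where $\Lambda$ is the Dirichlet-to-Neumann operator of $\Si^*$. This operator is elliptic of order one, and hence Fredholm.
\end{proof}

\subsection{Proof of Proposition \ref{prop:tame}}
We use the following consequence of the o-minimality of $\R_{\mathrm{an,exp}}$ and its analytic cell decomposition, both due to van den Dries and Miller \cite{DM}. Let $Q$ be a compact cube. Let $D\subset Q$ be defined by finitely many equations and inequalities which involve only polynomials, the exponential function, and functions that are real analytic near $Q$. Then $D$ is a finite union of connected real analytic submanifolds.

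By Lemma \ref{lemma:fredholm} and the analytic implicit function theorem, we can carry out a Lyapunov--Schmidt reduction of \eqref{eq:system}. It gives a compact cube $Q$ centred at $0$, with coordinates $x=(\kappa,\tau,t,\lambda)$, and real analytic maps $U(x)$, $\xi(x)$ and $F(x)\in\R^j$ defined near $Q$. If $F(x)=0$, then $(U(x),\xi(x),\tau,t,\lambda)$ solves \eqref{eq:system}, and every solution close to $(u,0,0,0,0)$ arises in this way.

The function
\[
H(x)=\int_S\big|k\big(U(x),g_{\tau,\xi(x)}\big)\big|^2_{g_0}\,\dd v_{g_0}
\]
is also real analytic. So the set
\[
D=\big\{x\in Q:\ F(x)=0,\ H(x)=0,\ \lambda_i>0\text{ and }|t_i|^2=e^{-2/\lambda_i}\text{ for all }i\big\}
\]
is a finite union of connected real analytic submanifolds. For large $k$ it contains a point corresponding to $u_k$.

Let $x\in D$. Then $U(x)\circ\Phi_{\xi(x)}^{-1}$ extends to a harmonic map on $\Si(\tau,t)$. Its Hopf differential is holomorphic and vanishes on $S$, so it vanishes on the necks as well. We obtain a minimal surface spanning $\ga$. By boundary regularity its boundary parametrisation is smooth, and hence so is $\xi(x)$.

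Locally in $x\in D$ we can identify the necks with fixed cylinders, by diffeomorphisms which depend smoothly on $t$. The metrics $g_{\tau,\xi(x)}$ then extend to metrics on a fixed surface with boundary $C$. They depend smoothly on $x$ in $C^{3,\alpha}$, and the minimal surfaces are the harmonic extensions of $\ga$. So each of the finitely many submanifolds is a smooth family. \qed

\section{Smooth families of minimal surfaces}\label{sect:fam}

\begin{proof}[Proof of Lemma \ref{lemma:family}]
It suffices to consider a path $u_s=\ga_{g_s}$, $s\in[0,1]$, on a fixed surface $\Si$. By Schauder theory $s\mapsto u_s$ is smooth as a map into $C^{4,\alpha}$. The area of $u_s$ equals $E_{1/2}(\ga,g_s)$, which is constant by \eqref{eq:var}.

Now let $\ga$ be bumpy. The field $(\partial_su_s)^\perp$ solves \eqref{eq:jacobi} and vanishes on $\pSi$, so it is zero by (N1). Away from the branch points we can therefore write
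\[
\partial_su_s=\dd u_s(X_s).
\]
Here $X_s$ is a vector field which is of class $C^1$ jointly in $s$ and the point, and which vanishes on $\pSi$. We claim that it extends with this regularity across the branch points.

Let $p$ be a branch point of $u_{s_0}$. By (B1) and (N2) it is an interior point of order one, we have $n=3$, and $\dd N_{s_0}(p)\neq0$. Choose isothermal coordinates $z$ for $g_s$ near $p$ which depend smoothly on $s$, and put
\[
a=\partial_z(u_s^1+iu_s^2),\qquad b=\partial_z(u_s^1-iu_s^2),\qquad c=\partial_zu_s^3 .
\]
These functions are holomorphic and satisfy $ab+c^2=0$. After a rotation of $\R^3$ we may assume that for $s=s_0$ the function $a$ has a simple zero at $p$. For $s$ near $s_0$ it then has exactly one zero near $p$. This zero is simple, and $c$ vanishes there. So $c/a$ is holomorphic near $p$, and by Cauchy's formula it depends smoothly on $s$.

The tangent plane is determined by $[a:b:c]=[1:-(c/a)^2:c/a]$. Hence the Gauss map $N_s$ also depends smoothly on $s$ near $(s_0,p)$. As $N_s$ is conformal and $\dd N_{s_0}(p)\neq0$, the differential $\dd N_s$ is invertible there.

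Differentiating $N_s\cdot\dd u_s=0$ with respect to $s$ gives $\partial_sN_s=\dd N_s(X_s)$ away from the branch points. So the formula $X_s=(\dd N_s)^{-1}\partial_sN_s$ provides the claimed extension.

Let $\psi_s$ be the flow of $-X_s$. Then $u_s\circ\psi_s=u_0$. Since both $u_s$ and $u_0$ are weakly conformal with finitely many branch points, $\psi_s\colon(\Si,g_0)\to(\Si,g_s)$ is a conformal diffeomorphism. So all members of the family are the same minimal surface.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al1} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.

\bibitem{Al2} W. K. Allard, \emph{On the first variation of a varifold: boundary behavior}, Ann. of Math. 101 (1975), 418--446.

\bibitem{An} M. T. Anderson, \emph{Curvature estimates for minimal surfaces in $3$-manifolds}, Ann. Sci. \'Ecole Norm. Sup. 18 (1985), 89--105.

\bibitem{BTo} R. B\"ohme and F. Tomi, \emph{Zur Struktur der L\"osungsmenge des Plateauproblems}, Math. Z. 133 (1973), 1--29.

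\bibitem{BTr} R. B\"ohme and A. J. Tromba, \emph{The index theorem for classical minimal surfaces}, Ann. of Math. 113 (1981), 447--499.

\bibitem{DP} F. Da Lio and A. Pigati, \emph{Free boundary minimal surfaces: a nonlocal approach}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 20 (2020), 437--489.

\bibitem{DHT} U. Dierkes, S. Hildebrandt and A. J. Tromba, \emph{Regularity of minimal surfaces}, Grundlehren Math. Wiss. 340, Springer, 2010.

\bibitem{DM} L. van den Dries and C. Miller, \emph{On the real exponential field with restricted analytic functions}, Israel J. Math. 85 (1994), 19--56.

\bibitem{EWW} T. Ekholm, B. White and D. Wienholtz, \emph{Embeddedness of minimal surfaces with total boundary curvature at most $4\pi$}, Ann. of Math. 155 (2002), 209--234.

\bibitem{GH} R. Gulliver and S. Hildebrandt, \emph{Boundary configurations spanning continua of minimal surfaces}, Manuscripta Math. 54 (1986), 323--347.

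\bibitem{HS} R. Hardt and L. Simon, \emph{Boundary regularity and embedded solutions for the oriented Plateau problem}, Ann. of Math. 110 (1979), 439--486.

\bibitem{HK} J. H. Hubbard and S. Koch, \emph{An analytic construction of the Deligne--Mumford compactification of the moduli space of curves}, J. Differential Geom. 98 (2014), 261--313.

\bibitem{Ja} R. Jakob, \emph{Finiteness of the set of solutions of Plateau's problem for polygonal boundary curves}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 24 (2007), 963--987.

\bibitem{JS} J. Jost and M. Struwe, \emph{Morse--Conley theory for minimal surfaces of varying topological type}, Invent. Math. 102 (1990), 465--499.

\bibitem{Liu} C.-C. M. Liu, \emph{Moduli of $J$-holomorphic curves with Lagrangian boundary conditions and open Gromov--Witten invariants for an $S^1$-equivariant pair}, arXiv:math/0210257.

\bibitem{Mo1} F. Morgan, \emph{A smooth curve in $\R^3$ bounding a continuum of minimal manifolds}, Arch. Rational Mech. Anal. 75 (1981), 193--197.

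\bibitem{Mo2} F. Morgan, \emph{On finiteness of the number of stable minimal hypersurfaces with a fixed boundary}, Bull. Amer. Math. Soc. 13 (1985), 133--136.

\bibitem{RSW} M. Rupflin, M. Struwe and C. Wright, \emph{Flowing to free boundary minimal surfaces}, arXiv:2605.19574.

\bibitem{RT} M. Rupflin and P. M. Topping, \emph{Flowing maps to minimal surfaces}, Amer. J. Math. 138 (2016), 1095--1115.

\bibitem{To} F. Tomi, \emph{On the local uniqueness of the problem of least area}, Arch. Rational Mech. Anal. 52 (1973), 312--318.

\bibitem{TT} F. Tomi and A. J. Tromba, \emph{The index theorem for minimal surfaces of higher genus}, Mem. Amer. Math. Soc. 117 (1995), no. 560.

\bibitem{W1} B. White, \emph{The space of $m$-dimensional surfaces that are stationary for a parametric elliptic functional}, Indiana Univ. Math. J. 36 (1987), 567--602.

\bibitem{W2} B. White, \emph{Curvature estimates and compactness theorems in $3$-manifolds for surfaces that are stationary for parametric elliptic functionals}, Invent. Math. 88 (1987), 243--256.

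\bibitem{W3} B. White, \emph{Lectures on minimal surface theory}, arXiv:1308.3325.

\bibitem{W4} B. White, \emph{Generic transversality of minimal submanifolds and generic regularity of two-dimensional area-minimizing integral currents}, arXiv:1901.05148.

\end{thebibliography}

\end{document}
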